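\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\bE}{\mathbf{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tO}{\tilde O}
\DeclareMathOperator{\cut}{cut}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\esc}{esc}
\DeclareMathOperator{\diag}{diag}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{Latin transversals up to the asymptotically optimal threshold,\\ in sub-linear time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Lopsided Lov\'asz Local Lemma shows that an $n\times n$ matrix has a Latin transversal if no color appears more than $(27/256)n$ times. Harris \& Srinivasan showed that one can be found in time $O(n)$, the square root of the input size. We replace $27/256$ by $1-o(1)$, which is best possible: there is an absolute constant $\delta>0$ such that, for large $n$, a bound of $n-n^{1-\delta}$ appearances suffices. The proof is algorithmic and remains sub-linear. If each color appears at most $(1-\epsilon)n$ times, it finds a Latin transversal in expected time $n(\epsilon^{-1}\log n)^{O(1)}$.

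The main tool is a resampling process on bipartite matchings, which approaches prescribed marginals at a uniform rate and changes only a few edges per step. We also give applications to partial transversals and to enumeration.
\end{abstract}

\smallbreak\noindent\textbf{Key words and phrases:} Latin transversals, rainbow matchings, Lov\'asz Local Lemma, resampling, dependent rounding, sub-linear algorithms.

\section{Introduction}
Let $A$ be an $n\times n$ matrix with colored cells, and let $\Delta$ be the largest number of cells that share a color. A \emph{Latin transversal} is a set of $n$ cells, no two of which have the same row, column or color. How large may $\Delta$ be if we want to guarantee that one exists?

Erd\H{o}s \& Spencer \cite{es} introduced the Lopsided Lov\'asz Local Lemma to show that $\Delta\le(n-1)/16$ is enough. The cluster-expansion criterion of Bissacot et al.\ \cite{bfps} raised this to $(27/256)n\approx0.105n$. The problem has become a benchmark for algorithms in the style of Moser \& Tardos \cite{mt}. Harris \& Srinivasan made the bound constructive in \cite{hsperm}, and then obtained a sub-linear algorithm.

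\begin{theorem}[{\cite[Theorem 4.1]{hs}}]\label{thm:hs}
If $\Delta\le(27/256)n$, then a Latin transversal can be found in expected time $O(n)$.
\end{theorem}

Here, and throughout this paper, reading an entry of $A$ takes constant time, as do operations on words of $O(\log n)$ bits; a color fits in a word. To our knowledge, $27/256$ has remained the best constant even for existence. In the other direction, the addition table of $\mathbb Z_n$ for even $n$ has $\Delta=n$ and no Latin transversal. Our main result is that the right constant is $1$.

\begin{theorem}\label{thm:main}
There are absolute constants $\delta>0$ and $n_0$ with the following property. Suppose that $n\ge n_0$ and $\Delta\le(1-\epsilon)n$, where $\epsilon\ge n^{-\delta}$. Then $A$ has a Latin transversal, and a Las Vegas algorithm finds one in expected time $n(\epsilon^{-1}\log n)^{O(1)}$.
\end{theorem}

We compare this with earlier work under three headings.

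\smallskip\noindent\textbf{(a) The threshold for full transversals.} A bound of $(1-o(1))n$ was known when no color repeats within a row or column, by work of Montgomery, Pokrovskiy \& Sudakov \cite{mps}. Theorem~\ref{thm:main} has no such hypothesis. A row may, for instance, contain just two colors.

\smallskip\noindent\textbf{(b) Partial transversals.} Beyond $27/256$, the known results for general matrices give only \emph{partial} Latin transversals \cite{stein,hs,harris,am}. For example, Anastos \& Morris \cite{am} find $(1-\beta/4-o(1))n$ cells when $\Delta\le\beta n$. The closest work to ours is that of Chakraborti, Christoph, Hunter, Montgomery \& Petrov \cite{cchmp}, who show that $n-n^{1-\Omega(1)}$ cells exist when $\Delta\le n$. For every fixed $\beta<1$ we get all $n$ cells. For $\beta=1$ we recover their existence bound, and for fixed $\epsilon$ we find $(1-\epsilon)n$ cells in sub-linear time (Corollary~\ref{cor:partial}).

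\smallskip\noindent\textbf{(c) Enumeration.} The output of our algorithm is spread out enough to show that there are at least $n!\,(\epsilon^{-1}\log n)^{-O(n)}$ Latin transversals (Corollary~\ref{cor:count}).

\smallskip
We do not determine the second-order term of the threshold. Our $\delta$ is small, and a construction of \cite{cchmp} shows that it cannot exceed $1/2$ (Corollary~\ref{cor:threshold}). Also, in the range covered by Theorem~\ref{thm:hs}, our algorithm is slower by a polylogarithmic factor.

\subsection{Technical overview}
We call the cells of one color in one row or column a \emph{star} if there are many of them; the other cells are \emph{light}. As in \cite{cchmp}, we first match rows and columns at random to the colors of their stars. For a full transversal this step is delicate, since a row which consists of a few stars must never be left without one.

We use a resampling process for it. A row or column draws a new star, the previous holder of that color draws again, and so on until a free color is reached. This is the alternating random walk of Goel, Kapralov \& Khanna \cite{gkk}; see \cite{bbw} for another use of such walks. We choose the starting point so that every row and column is resampled at the same rate, whatever the current state. The process then drifts linearly towards the desired marginals, and linear statistics are concentrated. Swap rounding \cite{cvz} also gives concentration for matchings, but it leaves some vertices unmatched.

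One star per row is not enough. If the matrix is made of monochromatic rectangles, the chosen stars can fall into disconnected clusters, and a small imbalance in a cluster rules out a perfect matching. We therefore let some rows and columns hold a \emph{spare} star, and prove that the usable cells then form an expander. This lets us correct an approximate fractional solution to an exact one.

Finally, we keep only the cells in random diagonal blocks of size $(\epsilon^{-1}\log n)^{O(1)}$. This is what makes the algorithm sub-linear. The blocks are rounded one at a time, with the usual semi-random rescaling of surviving colors. Each block inherits the expansion, so it receives a \emph{perfect} matching and nothing is left over.

\subsection{Outline}
Section~\ref{sec:prelim} fixes parameters and collects standard tools. Section~\ref{sec:process} defines and analyzes the resampling process. Section~\ref{sec:frac} builds the fractional solution, and Section~\ref{sec:round} rounds it. Section~\ref{sec:apps} proves Theorem~\ref{thm:main} and its corollaries.

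\section{Preliminaries}\label{sec:prelim}
A \emph{line} is a row or a column. We use $i$ for rows, $j$ for columns, $\ell$ for lines and $c$ for colors, and $[E]$ is the indicator of $E$. We may assume that $\epsilon\le1/10$, and we set
$$
\eta=\epsilon/10,\qquad L=\lceil\epsilon^{-1}\ln n\rceil,\qquad \zeta=L^{-a},\qquad\gamma=\zeta^5,\qquad b=\zeta^{-24},
$$
where the integer $a$ is a large absolute constant. We take $\delta=1/(130a)$, so that $n\ge b^5$ for large $n$.

We write $f\lesssim g$, or $f=\tO(g)$, if $|f|\le L^Cg$ for an absolute constant $C$ \emph{that does not depend on $a$}. For example, $1/\eta\lesssim1$. We choose $a$ after all such constants, so a term $\tO(\zeta)$ is smaller than any of the fixed powers of $1/L$ that we compare it with. A quantity is \emph{negligible} if it is $n^{-\omega(1)}$, and an event holds \emph{whp} if it fails with negligible probability. We take union bounds over polynomially many such events without comment.

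\subsection{Concentration}
The norm of a matrix is its spectral norm. Scalars are treated as $1\times1$ matrices.

\begin{lemma}[{Matrix Freedman inequality \cite[Corollary 1.3]{tropp}}]\label{lem:freedman}
Let $D_1,D_2,\dots$ be a finite martingale difference sequence of $d_1\times d_2$ matrices with $\|D_t\|\le R$. Suppose that $\sum_t\bE_{t-1}D_tD_t^\top$ and $\sum_t\bE_{t-1}D_t^\top D_t$ always have norm at most $V$. Then
$$
P\Bigl(\bigl\|\textstyle\sum_tD_t\bigr\|\ge\tau\Bigr)\le(d_1+d_2)\exp\Bigl(-\frac{\tau^2/2}{V+R\tau/3}\Bigr).
$$
In particular, if $d_1,d_2\le n^{O(1)}$, then whp $\|\sum_tD_t\|\lesssim R+\sqrt V$.
\end{lemma}

To bound $V$ we use three consequences of Cauchy--Schwarz, and their transposes. First, subtracting the mean of a random matrix $F$ can only decrease $\bE FF^\top$ in the semidefinite order. The other two are
\begin{align}
\Bigl(\sum_{k=1}^rF_k\Bigr)\Bigl(\sum_{k=1}^rF_k\Bigr)^\top&\preceq r\sum_{k=1}^rF_kF_k^\top,\label{eq:cs1}\\
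FF^\top&\preceq\beta\diag(\text{row sums of }F)\quad\text{if $F\ge0$ has column sums at most $\beta$.}\label{eq:cs2}
\end{align}

\begin{lemma}[{\cite[Proposition 1.1]{chatterjee}}]\label{lem:perm}
Let $Z=\sum_ka_{k,\pi(k)}$, where all $a_{k,k'}\in[0,1]$ and $\pi$ is a uniformly random permutation. Then $P(|Z-\bE Z|\ge\tau)\le2\exp(-\tau^2/(4\bE Z+2\tau))$.
\end{lemma}

\subsection{Cuts}
A \emph{cut} of a square matrix $y$ is a function $x$ from its lines to $\{0,1\}$. Its size $|x|$ is the smaller of the number of zeros and the number of ones. Let $\cut_y(x)=\sum_{i,j}y_{ij}|x_i-x_j|$. We call $y\ge0$ an \emph{$h$-expander} if $\cut_y(x)\ge h|x|$ for all $x$. We write $\one$ for the all-ones matrix.

\begin{lemma}\label{lem:cuts}
For $m\times m$ matrices, the following hold.
\begin{enumerate}
\item[(a)] If the norm of $D$ and the absolute values of its line sums are at most $\tau$, then $|\cut_D(x)|\le2\tau|x|$.
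\item[(b)] Suppose that $y\ge0$ has line sums at least $1-\tau$, and $\|y-\beta\one\|\le1-\kappa$ for some $\beta\ge0$ and $\kappa>\tau$. Then $y$ is a $(\kappa-\tau)/2$-expander.
\item[(c)] If $y$ is a doubly stochastic $h$-expander, then $\|y-\one/m\|\le1-h^2/2$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), assume that $x$ has $|x|$ ones and use $|x_i-x_j|=x_i+x_j-2x_ix_j$.

For (b), subtract a constant from $x$ to get a vector $x'$ with sum zero, so that $\|x'\|^2\ge|x|/2$. The sums of $x'$ over rows and over columns are opposite. Hence $2\sum y_{ij}x_i'x_j'\le(1-\kappa)\|x'\|^2$, and $\cut_y(x)=\sum y_{ij}(x'_i-x'_j)^2\ge(\kappa-\tau)\|x'\|^2$.

Part (c) is Cheeger's inequality \cite{chung} for the weighted bipartite graph defined by $y$, whose second eigenvalue is $\|y-\one/m\|$.
\end{proof}

\begin{lemma}\label{lem:balance}
Let the square matrix $y\ge0$ have line sums $1\pm\tau$, and let $r^+\ge0$ and $0\le r^-\le y$. Suppose that every cut $x$ satisfies
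$$
\sum_{i,j}r^+_{ij}(x_i-x_j)_++\sum_{i,j}r^-_{ij}(x_j-x_i)_+\ge\tau|x|.
$$
Then there is a doubly stochastic $y^*$ with $y-r^-\le y^*\le y+r^+$.
\end{lemma}
\begin{proof}
Form a network with an arc $i\to j$ of capacity $r^+_{ij}$ and an arc $j\to i$ of capacity $r^-_{ij}$. Row $i$ has supply $1-\sum_jy_{ij}$, and column $j$ has supply $\sum_iy_{ij}-1$. The supplies sum to zero, so the set $\{\ell:x_\ell=1\}$ has total supply at most $\tau|x|$. By hypothesis this is at most the capacity leaving the set. By the max-flow min-cut theorem, some flow meets all supplies, and we add it to $y$.
\end{proof}

\section{A resampling process for stars}\label{sec:process}
\subsection{Stars and agents}
From each line $\ell$ we sample $\zeta^{-8}$ cells, uniformly and independently. Let $z(\ell,c)$ be the fraction of them with color $c$. Whenever $z(\ell,c)\ge\gamma$, we create a \emph{star} $s$ of color $c$, \emph{owned} by $\ell$, and put $z_s=z(\ell,c)$. If $\ell$ is a row, then $s$ consists of all cells of color $c$ in $\ell$. If $\ell$ is a column, then $s$ consists of those cells of color $c$ in $\ell$ which are not in the star of a row. Cells in no star are \emph{light}.

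By the Chernoff bound, whp the true frequency of $c$ in $\ell$ is $(1\pm\zeta/2)z(\ell,c)$ if $z(\ell,c)\ge\gamma$, and is at most $2\gamma$ otherwise. In that case at most $2/\gamma$ rows own a star of any one color, so the star of a column loses at most $2/\gamma$ cells. We therefore assume from now on that
\begin{equation}\label{eq:stars}
|s|=(1\pm\zeta)z_sn\ \text{ for each star $s$, and each line has at most $2\gamma n$ light cells of each color.}
\end{equation}

Let $o_\ell\le1$ be the sum of $z_s$ over the stars of $\ell$, and let $q_\ell=\max(1-\eta,o_\ell)$. We call $\ell$ \emph{rigid} if $o_\ell\ge1-\eta$. For a star $s$ of $\ell$, put $p_s=z_s/q_\ell\ge\gamma$.

Each line has a \emph{main agent}, and each rigid line also has a \emph{spare agent}. The \emph{options} of an agent are the stars of its line and the empty option $\emptyset$. Each agent $u$ has a distribution $p(u,\cdot)$ on its options. A main agent gives probability $p_s$ to star $s$, a spare agent gives it probability $\eta p_s$, and the remaining probability goes to $\emptyset$. Note that the main agent of a rigid line gives probability zero to $\emptyset$.

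Let $d_c$ be the sum of $p(u,s)$ over all agents $u$ and all stars $s$ of color $c$. Let $\lambda_cn$ be the number of light cells of color $c$. The stars of color $c$ contain at most $(1-\epsilon-\lambda_c)n$ cells, so (\ref{eq:stars}) gives $d_c\le(1+3\eta)(1-\epsilon-\lambda_c)$. Hence
\begin{equation}\label{eq:slack}
1-d_c\ge\lambda_c+7\eta.
\end{equation}

A \emph{state} $X$ specifies an option \emph{held} by each agent, such that the stars held by different agents have different colors. These colors are also said to be held; the others are \emph{free}.

\subsection{The process}
Fix a state $X$. A \emph{walk} from an agent proceeds as follows, without changing $X$. The current agent $u$ picks an option from $p(u,\cdot)$. If it picks $\emptyset$ or a star of free color, the walk stops. Otherwise the walk moves to the agent holding that color, which may be $u$ itself.

We divide the picks of a walk into \emph{pieces} by loop-erasure. Whenever the walk arrives at an agent already on its current path, the resulting cycle is removed and forms a piece. The path remaining at the end is the last piece. To \emph{apply} a piece, we let each agent on it take the option that it picked there. This yields a valid state: each agent takes the color given up by its successor, except that the last agent of a path takes $\emptyset$ or a free color.

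Let $\rho(u)=1-d_c$ if $u$ holds the color $c$, and let $\rho(u)=1$ if $u$ holds $\emptyset$. By (\ref{eq:slack}), $\rho(u)\ge\eta$. Let $N\le4n$ be the number of agents, and put $\Lambda=L^2$, $\theta=1/(N\Lambda)$ and $T=L^2/\theta$. The process is:
\begin{enumerate}
\item[1.] Let $X^0$ be the state in which every agent holds $\emptyset$.
\item[2.] For $t=1,\dots,T$, obtain $X^t$ from $X^{t-1}$ as follows:
\begin{enumerate}
\item[2a.] Choose an agent $u$ uniformly. With probability $\rho(u)$, run a walk from $u$ for up to $\Lambda$ picks.
\item[2b.] Choose $k\in\{1,\dots,\Lambda\}$ uniformly. If a walk was run, has stopped, and has a $k$th piece, apply that piece. Otherwise change nothing.
\end{enumerate}
\end{enumerate}

\begin{lemma}\label{lem:drift}
In any state, the following hold for every agent $u$.
\begin{enumerate}
\item[(a)] A walk from $u$ has probability at least $\eta$ of never returning to $u$, and negligible probability of making more than $\Lambda$ picks.
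\item[(b)] For each option $\omega$, the next step applies a piece in which $u$ picks $\omega$ with probability $\theta\,p(u,\omega)$, minus a negligible amount.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $Q(u,u')$ be the probability that a walk moves from $u$ to $u'$. Column $u'$ of $Q$ sums to exactly $1-\rho(u')\le1-\eta$. So a walk makes more than $k$ picks with probability at most $N(1-\eta)^k$. It follows that walks with more than $\Lambda$ picks have negligible probability, and contribute negligibly to the expected number of picks.

Let $\Gamma=(I-Q)^{-1}$, so that $\Gamma(u_0,u)$ is the expected number of visits to $u$ by a walk from $u_0$. The formula for the column sums says that the row vector $\rho$ equals $(1,\dots,1)(I-Q)$. Therefore
\begin{equation}\label{eq:green}
\sum_{u_0}\rho(u_0)\Gamma(u_0,u)=1.
\end{equation}
In particular, the probability $1/\Gamma(u,u)$ of never returning is at least $\rho(u)\ge\eta$. This proves (a).

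Every pick lies in exactly one piece, and a piece contains at most one pick by $u$. So, apart from the loss due to long walks, the probability in (b) is $\theta\sum_{u_0}\rho(u_0)\Gamma(u_0,u)\,p(u,\omega)$. Now use (\ref{eq:green}).
\end{proof}

By (b), the main agent of a rigid line holds $\emptyset$ at time $t$ with probability at most $(1-\theta/2)^t$. So whp all these agents hold stars at all times $t\ge T/2$.

\begin{definition}
A \emph{switch} $\xi$ is a set of pairs (agent, star) which all have the same agent or all have the same color. Its value $\xi(X)\in\{0,1\}$ is the number of these pairs that occur in $X$. Its target is $\bar\xi=\sum_{(u,s)\in\xi}p(u,s)\le1$.
\end{definition}

\begin{lemma}\label{lem:conc}
Let $\xi_1,\dots,\xi_r$ be disjoint switches. Let $F_1,\dots,F_r$ be fixed matrices, of dimensions $n^{O(1)}$, such that $\sum F_kF_k^\top$ and $\sum F_k^\top F_k$ have norm at most $V$. Then whp, for all $T/2\le t\le T$,
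$$
\Bigl\|\sum_k\bigl(\xi_k(X^t)-\bar\xi_k\bigr)F_k\Bigr\|\lesssim\sqrt V.
$$
\end{lemma}
\begin{proof}
Call the sum $Y_t$. By Lemma~\ref{lem:drift}(b), $Y_t=(1-\theta)Y_{t-1}+D_t$ for martingale differences $D_t$, up to a term whose norm is a negligible multiple of $\sqrt V$. We also have $(1-\theta)^t\le e^{-L^2/2}$. So it suffices to bound $\sum_{t'\le t}(1-\theta)^{t-t'}D_{t'}$.

A step changes at most $2\Lambda$ of the switches, and it changes any given switch with probability at most $\theta$. Thus $\|D_{t'}\|\le4\Lambda\sqrt V$. By (\ref{eq:cs1}), $\bE_{t'-1}D_{t'}D_{t'}^\top\preceq2\Lambda\theta\sum F_kF_k^\top$, and similarly for the transpose. Since $\sum_{t'}(1-\theta)^{2(t-t')}\le1/\theta$, the claim follows from Lemma~\ref{lem:freedman}.
\end{proof}

\subsection{The joint distribution of main and spare stars}
The two stars of a rigid line can be strongly correlated, and some pairs of stars can never be held together. We show that the pairs which do occur still cross every cut often enough. We state this for rows; the same holds for columns.

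For a star $s$ of a row, let $v_s$ be the uniform distribution on its columns, and let $v_\emptyset=0$. For a rigid row $i$, let $v_i^t$ and $\tilde v_i^t$ be the vectors of the options held in $X^t$ by its main and spare agents, and let $\bar v_i=\sum_sp_sv_s$. By (\ref{eq:stars}), $v_s(j)\le2/(\gamma n)$, and $1/(2n)\le\bar v_i(j)\le2/n$ whenever row $i$ owns the cell $(i,j)$. Summing over rigid rows, define
$$
B(j,j')=\sum_i\bar v_i(j)\bar v_i(j'),\qquad B^t(j,j')=\sum_iv_i^t(j)\bar v_i(j'),\qquad K^t(j,j')=\sum_iv_i^t(j)\tilde v_i^t(j').
$$
We extend these functions additively to sets of columns, and write $\bar J$ for the complement of $J$.

\begin{lemma}\label{lem:spare}
Whp, $B^t(j,j')=B(j,j')\pm n^{-5/4}$ for all $j,j'$ and all $t\ge T/2$, and every set $J$ of columns satisfies
$$
B(J,\bar J)\lesssim K^T(J,\bar J)+n^{-5/4}|J||\bar J|.
$$
\end{lemma}
\begin{proof}
The first claim is Lemma~\ref{lem:conc} with $V=O(\gamma^{-2}n^{-3})$.

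For the second, fix the state $X^t$ and a rigid row $i$, with main agent $u$ and spare agent $\tilde u$. Run a walk from $\tilde u$, and consider the piece containing its first pick $s'$. If this piece were applied, $\tilde u$ would hold $s'$ and $u$ would hold some option $s^*$. Let
$$
G^t(j,j')=\sum_i\rho(\tilde u)\,\bE\bigl[v_{s^*}(j)v_{s'}(j')\bigr].
$$
A step involves $u$ or $\tilde u$ with probability at most $2\theta$. Hence, entrywise and up to negligible terms,
$$
\bE[K^{t+1}\mid X^t]\ge(1-2\theta)K^t+\theta G^t.
$$
A step changes an entry of $K^t$ by at most $4\Lambda/(\gamma n)^2$. We unroll the recurrence and apply Lemma~\ref{lem:freedman} to each entry. The martingale part is $\tO(\theta^{-1/2}(\gamma n)^{-2})$, so whp
\begin{equation}\label{eq:unroll}
K^T(j,j')\ge\sum_{T/2\le t<T}\theta(1-2\theta)^{T-1-t}G^t(j,j')-n^{-5/4}.
\end{equation}
The coefficients on the right sum to at least $1/3$. By the first claim, it now suffices to prove, for every state and every $J$, that
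\begin{equation}\label{eq:create}
G^t(J,\bar J)\ge\tfrac12\eta^3B^t(J,\bar J).
\end{equation}

We prove (\ref{eq:create}) one row at a time. We may assume that $u$ holds a star $s_0$. Write $f(s)=v_s(J)$. The \emph{excursion} is the part of the walk up to the time when it stops or first returns to $\tilde u$. The piece containing $s'$ is the loop-erasure of the excursion. Therefore $s^*$ is either $s_0$ or the last pick that $u$ makes during the excursion.

For a star $s$ of row $i$, let $\esc(s)$ be the probability that, after $s$ is picked, the excursion ends without a further visit to $u$. The agent $u$ never picks $\emptyset$, so Lemma~\ref{lem:drift}(a) gives $\bar e:=\sum_sp_s\esc(s)\ge\eta$. Given $s'$, the excursion avoids $u$ with probability $\esc(s')$, and then $s^*=s_0$. Otherwise, by the strong Markov property, the last pick of $u$ equals $s$ with probability $p_s\esc(s)/\bar e$. Put $\psi=\sum_sp_s\esc(s)f(s)/\bar e$. Since $\min(f(s_0),f(s))\ge f(s_0)f(s)$, we get
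$$
\bE[f(s^*)\mid s']\ge f(s_0)\bigl(\esc(s')+(1-\esc(s'))\psi\bigr)\ge f(s_0)\max(\esc(s'),\psi).
$$
As $\rho(\tilde u)\ge\eta$, row $i$ contributes to $G^t(J,\bar J)$ at least
$$
\eta^2f(s_0)\sum_{s'}p_{s'}(1-f(s'))\max(\esc(s'),\psi).
$$
If $\psi\ge1/2$, the sum is at least $\bar v_i(\bar J)/2$. If $\psi<1/2$, it is at least $\bar e(1-\psi)\ge\eta/2$. In both cases the contribution is at least $\frac12\eta^3v_i^t(J)\bar v_i(\bar J)$, which proves (\ref{eq:create}).
\end{proof}

\section{An expanding fractional solution}\label{sec:frac}
From now on, ``held'' and ``free'' refer to the final state $X^T$. We define two matrices with disjoint supports:
\begin{itemize}
\item $w'$ equals $1/(z_sn)$ on each star $s$ held by a main agent, and $1/n$ on each light cell of free color;
\item $w''$ equals $1/(z_sn)$ on each star $s$ held by a spare agent.
\end{itemize}
All their other entries are zero. Let $w=w'+w''$. The transversal will lie in the support of $w$. Within this support a held color occurs in only one line, so it cannot be repeated. Only the light cells can conflict. Accordingly, the \emph{load} of a color $c$ in a matrix $y$ means the sum of $y$ over the \emph{light} cells of color $c$.

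The goal of this section is the following.

\begin{theorem}\label{thm:frac}
There is a number $\kappa=L^{-O(1)}$, with exponent independent of $a$, such that whp there is a doubly stochastic matrix $y^*$ satisfying:
\begin{enumerate}
\item[(a)] $\kappa w\le y^*\le w/\kappa$;
\item[(b)] every color has load at most $1-5\eta$;
\item[(c)] $\|y^*-\one/n\|\le1-\kappa$.
\end{enumerate}
\end{theorem}

\subsection{An approximate solution}
Let $H_\ell$ indicate that the main agent of $\ell$ holds a star. Define
$$
\sigma_s=\frac{[\text{a main agent holds $s$}]}{p_s},\qquad
\alpha_c=\frac{[\text{$c$ is free}]}{1-d_c},\qquad
g_\ell=\begin{cases}1&\text{if $\ell$ is rigid,}\\[2pt] \dfrac{1-q_\ell H_\ell}{1-o_\ell}&\text{otherwise.}\end{cases}
$$
Then $\sigma_s\le1/\gamma$, $\alpha_c\le1/\eta$ and $\eta\le g_\ell\le1/\eta$. Each of $\sigma_s-1$, $\alpha_c-1$ and $g_\ell-1$ is a multiple of $\xi(X^T)-\bar\xi$ for a switch $\xi$. The coefficients are at most $1/\gamma$, $1/\eta$ and $1/\eta$ in absolute value, respectively.

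Let $D$ be the matrix with entry $(\alpha_c-1)/n$ on each light cell of color $c$, and zero elsewhere. Lemma~\ref{lem:conc} shows that whp the following hold.
\begin{enumerate}
\item[(E1)] For each line $\ell$, the sum of $(\sigma_s-1)/n$ over the stars of other lines that meet $\ell$ is $\tO(\zeta)$. Also, $w''$ has line sums at most $2$.
\item[(E2)] The norm and all line sums of $D$ are $\tO(\sqrt\gamma)$.
\item[(E3)] $\sum_\ell\beta_\ell(g_\ell-1)=\tO(\zeta)$ for each of polynomially many vectors $\beta$, fixed before the process is run, with $0\le\beta_\ell\le\zeta^2$ and $\sum_\ell\beta_\ell\le1$.
\end{enumerate}
For (E1) we take $V\le1/(\gamma^2n)$. In a line sum of $w''$, the line's own spare star contributes at most $1+\zeta$, and the other stars have total target at most $2\eta$. For (E2), write $D=\sum_c(\alpha_c-1)M_c/n$, where $M_c$ is the $0$-$1$ matrix of light cells of color $c$. Then (\ref{eq:cs2}) and (\ref{eq:stars}) give $V\le2\gamma/\eta^2$, and the same value serves for the line sums. For (E3) we take $V\le\zeta^2/\eta^2$.

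\begin{proposition}\label{prop:approx}
Whp there is a matrix $y$ with $\eta^2w'\le y\le\eta^{-3}w'$, with all line sums $1\pm\tO(\zeta)$, and with all loads at most $1-6\eta$.
\end{proposition}
\begin{proof}
On a cell of a star $s$, set $y=\sigma_sg_\ell/n$, where $\ell$ is the line through the cell that does not own $s$. On a light cell $(i,j)$ of color $c$, set $y=\alpha_cg_ig_j/n$. The factors in this product may be correlated, so we need to modify it for a few exceptional lines and colors.

\emph{Exceptional lines.} Row $i$ is exceptional if $|\sum_jD_{ij}g_j|>\zeta$, and likewise for columns. By (E2), there are $\tO(\gamma n/\zeta^2)=\tO(\zeta^3n)$ exceptional lines. A light cell of a line $\ell$ is \emph{thin} in $\ell$ if $\ell$ has fewer than $\zeta^{-2}$ light cells of that color. In the thin cells of an exceptional row we replace the factor $g_j$ by $1$. In the thin cells of an exceptional column we replace $g_i$ by $1$.

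\emph{Exceptional colors.} Before running the process, greedily choose disjoint \emph{bundles}, each consisting of $\zeta^{-2}$ light cells of one color in one line. Call the remaining light cells \emph{scattered}. Let $P_j$ be the $0$-$1$ matrix, indexed by rows and colors, whose $(i,c)$ entry is $1$ if $(i,j)$ is a scattered cell of color $c$. Then $\|P_j\|^2\le\zeta^{-2}$. By Lemma~\ref{lem:conc}, whp the matrix $D'=\sum_j(g_j-1)P_j/n$ has norm $\tO(\zeta^{-1}n^{-1/2})$. A color $c$ is exceptional if $|\sum_ig_iD'_{ic}|>\zeta$, so there are $\tO(\zeta^{-4})$ exceptional colors. In their light cells we replace both $g_i$ and $g_j$ by $1$.

The bounds $\eta^2w'\le y\le\eta^{-3}w'$ hold with or without these replacements. Each replacement changes an entry by $\tO(1/n)$. Apart from those made on its own account, a line sees $\tO(\zeta^3n+\gamma n\zeta^{-4})=\tO(\zeta n)$ replacements. A non-exceptional color sees $\tO(\zeta^{-2}\cdot\zeta^3n)=\tO(\zeta n)$ of them. So, at a cost of $\tO(\zeta)$, we may analyze each line and each color using only its own replacements.

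\emph{Line sums.} Consider a row $i$; columns are the same. By (E3) and (\ref{eq:stars}), its own stars contribute $q_iH_i\pm\tO(\zeta)$. We claim that its other cells contribute $g_i/n$ each, up to a total error of $\tO(\zeta)$. For cells in the stars of columns, this is (E1). If $i$ is not exceptional, then summing over its light cells gives $\sum\alpha_cg_j/n=\sum g_j/n\pm\zeta$, and we apply (E3). If $i$ is exceptional, then by (E3) the factor $g_j$ averages to $1\pm\tO(\zeta)$ over the light cells of each color that is not thin. In the thin cells it has been replaced by $1$. So the light cells contribute $g_i\sum\alpha_c/n\pm\tO(\zeta)$, and we apply (E2). This proves the claim. The line sum is therefore $q_iH_i+g_i(1-o_i)\pm\tO(\zeta)$. This equals $1\pm\tO(\zeta)$, by the definition of $g_i$ and because $H_i=1$ for rigid rows.

\emph{Loads.} An exceptional color has load exactly $\alpha_c\lambda_c$. Suppose that $c$ is not exceptional. By (E3), a bundle in line $\ell$ has $\sum g_ig_j=g_\ell\zeta^{-2}(1\pm\tO(\zeta))$. The scattered cells of color $c$ have $\sum g_ig_j/n=\sum g_i/n\pm\zeta$. Thus the load is $\alpha_c\sum_\ell\beta_\ell g_\ell\pm\tO(\zeta)$, for a fixed vector $\beta$ with $\beta_\ell\le2\gamma$ and $\sum\beta_\ell=\lambda_c$. By (E3) this is $\alpha_c\lambda_c\pm\tO(\zeta)$. Finally, (\ref{eq:slack}) gives $\alpha_c\lambda_c\le\lambda_c/(\lambda_c+7\eta)\le1-7\eta$.
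\end{proof}

\subsection{Expansion}
The matrix $y$ vanishes on the spare stars, so weight can be added there but not removed. For this reason we need a directed form of expansion. Define
$$
\cost(x)=\cut_{w'}(x)+\sum_{i,j}w''_{ij}(x_i-x_j)_+.
$$

\begin{proposition}\label{prop:expand}
There is a number $\phi=L^{-O(1)}$, with exponent independent of $a$, such that whp $\cost(x)\ge\phi|x|$ for every cut $x$.
\end{proposition}
\begin{proof}
Let $\mathcal E=\cost(x)+\zeta|x|$. We will show that
\begin{equation}\label{eq:allcells}
\frac1n\sum_{i,j}|x_i-x_j|\lesssim\mathcal E.
\end{equation}
The left side is at least $|x|/2$, by Lemma~\ref{lem:cuts}(b) with $y=\one/n$. Since $a$ is large, the term $\zeta|x|$ can be absorbed, and the proposition follows.

We treat three types of cells. The estimates that hold whp below do not involve $x$, so they serve for all cuts at once. Let $J=\{j:x_j=1\}$, and note that $n^{-5/4}|J||\bar J|\le\zeta|x|$.

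\emph{Light cells.} On a light cell we have $1/n=\alpha_c/n-D_{ij}\le w'_{ij}/\eta-D_{ij}$. By (E2) and Lemma~\ref{lem:cuts}(a), these cells contribute $\tO(\mathcal E)$ to (\ref{eq:allcells}).

\emph{Cells owned by non-rigid rows.} Here $i$ ranges over the non-rigid rows. If $(i,j)$ is in a star $s$ of row $i$, put $\tau_{ij}=\sigma_s/n$ and $\bar\tau_{ij}=1/n$; otherwise let both be zero. Put $\mu_{ij}=1/n$ if $(i,j)$ is light, $\mu_{ij}=\sigma_s/n$ if it is in a star $s$ of column $j$, and $\mu_{ij}=0$ otherwise.

The matrices $\tau,\bar\tau,\mu$ have row sums at most $2$. By (E1) and non-rigidity, $\mu$ has row sums at least $\eta/2$. We have $\sigma_s/n\le w'$ on each star $s$. Together with the previous case, this gives $\cut_\tau(x)+\cut_\mu(x)\lesssim\mathcal E$.

Whp, all pairs of columns satisfy
\begin{equation}\label{eq:pair}
\sum_i\bar\tau_{ij}\mu_{ij'}=\sum_i\tau_{ij}\mu_{ij'}\pm n^{-5/4}.
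\end{equation}
Indeed, the numbers $\mu_{ij'}$ are determined by the option that the main agent of $j'$ holds. For each of the possible options, we apply Lemma~\ref{lem:conc} to the corresponding fixed coefficients, with $V\le n(\gamma n)^{-4}$. Using (\ref{eq:pair}) and the triangle inequality,
\begin{align*}
\frac\eta2\cut_{\bar\tau}(x)&\le\sum_{i,j,j'}\bar\tau_{ij}\mu_{ij'}\bigl(|x_i-x_{j'}|+|x_{j'}-x_j|\bigr)\\
&\le2\cut_\mu(x)+\sum_{i,j,j'}\tau_{ij}\mu_{ij'}|x_{j'}-x_j|+2\zeta|x|\\
&\le4\cut_\mu(x)+2\cut_\tau(x)+2\zeta|x|\ \lesssim\ \mathcal E.
\end{align*}

\emph{Cells owned by rigid rows.} Here $i$ ranges over the rigid rows. We have $v_i^T(j)\le2w'_{ij}$ and $\tilde v_i^T(j)\le2w''_{ij}$. If $j\in J$ and $j'\notin J$, then $1\le|x_j-x_i|+(x_i-x_{j'})_+$. Hence $K^T(J,\bar J)\le2\cost(x)$, and Lemma~\ref{lem:spare} gives $B(J,\bar J)\lesssim\mathcal E$. Each $v_i^T$ is a probability distribution and $B$ is symmetric. Therefore
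\begin{align*}
\sum_{i,j}\bar v_i(j)|x_i-x_j|&\le\sum_{i,j'}v_i^T(j')|x_i-x_{j'}|+\sum_{j',j}B^T(j',j)|x_{j'}-x_j|\\
&\le2\cost(x)+2B(J,\bar J)+2\zeta|x|\ \lesssim\ \mathcal E.
\end{align*}
As $\bar v_i(j)\ge1/(2n)$ on the cells owned by $i$, these cells also contribute $\tO(\mathcal E)$.

For cells owned by columns, exchange rows with columns and replace $x$ by $1-x$. This leaves $\cost(x)$ and $|x|$ unchanged, so the last two cases apply again. This proves (\ref{eq:allcells}).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:frac}]
Take $y$ and $\phi\le1$ from the two propositions, and let $\kappa_0=\eta^3\phi/3$. By (E1), the matrix $y+\kappa_0w''$ has line sums $1\pm3\kappa_0$. Apply Lemma~\ref{lem:balance} to it, with $r^-=\eta y$ and $r^+=\eta y+w''$. The hypothesis holds because its left side is at least $\eta^3\cost(x)\ge3\kappa_0|x|$.

We obtain a doubly stochastic $y^*$ with $\kappa_0w\le y^*\le w/\kappa_0$. Its loads are at most $(1+\eta)(1-6\eta)\le1-5\eta$. Moreover $\cut_{y^*}(x)\ge\kappa_0\cost(x)\ge\kappa_0\phi|x|$. By Lemma~\ref{lem:cuts}(c), we may take $\kappa=(\kappa_0\phi)^2/2$.
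\end{proof}

\section{Rounding, one block at a time}\label{sec:round}
\subsection{Random blocks}
Write $n$ as a sum of integers $b_k\in\{b,b+1\}$. Partition the rows uniformly at random into groups of sizes $b_k$, and independently do the same for the columns. \emph{Block $k$} is the submatrix formed by the $k$th groups of rows and columns. Let $\hat w$ and $\hat y$ equal $(n/b)w$ and $(n/b)y^*$ inside the blocks, and zero outside them.

\begin{proposition}\label{prop:blocks}
Whp the following hold.
\begin{enumerate}
\item[(B1)] Each block has at most $4\gamma bL$ light cells of each color.
\item[(B2)] For any two distinct blocks, every perfect matching of the first has fewer than $L$ cells whose colors appear in the second.
\item[(B3)] $\hat y$ has line sums $1\pm\zeta$ and loads at most $1-4\eta$, and each of its blocks is a $\kappa/5$-expander.
\end{enumerate}
\end{proposition}
\begin{proof}
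For (B2), condition on the second block. Its colors occupy at most $4b^2n$ cells of $A$. Any $L$ given cells, in distinct rows and columns, all fall into the first block with probability at most $(2b/n)^{2L}$. So the failure probability is at most $(16b^4/n)^L$, which is negligible.

The same count shows that whp no block has $L$ cells of one color in distinct rows and columns. By K\"onig's theorem, the cells of each color in a block are then covered by fewer than $L$ lines. By (\ref{eq:stars}) and Lemma~\ref{lem:perm}, whp
\begin{equation}\label{eq:group}
\text{each line meets each group of crossing lines in at most $4\gamma b$ light cells of each color.}
\end{equation}
This gives (B1).

We turn to (B3). Let $M=1/(\kappa\gamma)$, so that the entries of $y^*$ are at most $M/n$. Given its block, a line sum of $\hat y$ has mean $b_k/b$ and terms at most $M/b$. By Lemma~\ref{lem:perm}, it is $1\pm\zeta$ whp. For the loads, condition on a partition of the rows for which every column satisfies (\ref{eq:group}). Each column then contributes at most $4\gamma/\kappa$ to the load of a given color, and the mean load is at most $(1+1/b)(1-5\eta)$. Lemma~\ref{lem:perm} applies again.

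For the expansion, suppose that we sample $b_k$ of $n$ vectors $u_1,\dots,u_n$ without replacement, where all $\|u_i\|^2\le R$. At each draw, the conditional mean of $uu^\top$ is at most $\sum_iu_iu_i^\top/(n-b_k)$ in the semidefinite order. By Lemma~\ref{lem:freedman}, whp
$$
\Bigl\|\sum_{\text{sample}}uu^\top\Bigr\|\le\Bigl(1+\frac2b\Bigr)\frac bn\Bigl\|\sum_{i=1}^nu_iu_i^\top\Bigr\|+\tO(R\sqrt b).
$$
Apply this to the rows of $y^*-\one/n$, with $R=M^2/n$. Then apply it to the columns of the resulting submatrix, with $R=2bM^2/n^2$. For the $k$th block $\hat y_k$ of $\hat y$, this gives
$$
\|\hat y_k-\one/b\|^2\le(1-\kappa)^2+\tO(M^2/\sqrt b)=(1-\kappa)^2+\tO(\zeta^2).
$$
So $\|\hat y_k-\one/b\|\le1-\kappa/2$, and Lemma~\ref{lem:cuts}(b) completes the proof.
\end{proof}

The algorithm does not know $\hat y$, but it can compute a substitute using the following result.

\begin{theorem}[\cite{young}]\label{thm:young}
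Consider a system $Py\le p$, $Cy\ge p'$, $y\ge0$ with non-negative coefficients. Suppose it has $m$ constraints, and each variable occurs in at most $d$ of them. In time $O(md\zeta^{-2}\log m)$, one can either determine that it is infeasible or find $y\ge0$ with $Py\le(1+\zeta)p$ and $Cy\ge p'$.
\end{theorem}

We take one variable for each cell in the support of $\hat w$. We require $\kappa\hat w\le y\le\hat w/\kappa$, line sums in $[1-\zeta,1+\zeta]$, and loads at most $1-4\eta$. Here $m=O(nb)$ and $d=O(1)$, and $\hat y$ is a solution. So Theorem~\ref{thm:young} returns a matrix $y^\circ$, supported on these cells, such that
\begin{equation}\label{eq:ycirc}
y^\circ\text{ has line sums $1\pm3\zeta$ and loads at most $1-3\eta$, and its blocks are $\kappa^3/5$-expanders.}
\end{equation}
The last property holds because $y^\circ\ge\kappa\hat w\ge\kappa^2\hat y$.

Let $\lambda_{k,c}$ be the load of color $c$ in block $k$ of $y^\circ$. The light entries of $y^\circ$ are at most $2/(\kappa b)$. So by (B1), $\lambda_{k,c}\le\beta:=8\gamma L/\kappa=\tO(\gamma)$.

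\subsection{The rounding algorithm}
We maintain a number $f_c$ for each free color, initially $1$. A color is \emph{unused} until it appears in the output. For each block $k$ in turn, we do the following:
\begin{enumerate}
\item[1.] Form a matrix $y'$ on block $k$. On stars it equals $y^\circ$. Each unused color $c$ with $\lambda_{k,c}>0$ independently selects one of its light cells in the block, with probability proportional to $y^\circ$. The selected cell gets the value $\lambda_{k,c}/f_c$. All other light cells get zero.
\item[2.] Find a doubly stochastic $y''\le(1+\eta)y'$ by a max-flow computation. If there is none, abort.
\item[3.] Write $y''$ as a convex combination of permutation matrices. Draw one of them according to its coefficient, and output its cells.
\item[4.] For each color $c$ that selected a cell, let $\pi_{k,c}$ be the entry of $y''$ in that cell. Multiply $f_c$ by $1-\pi_{k,c}$.
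\end{enumerate}

\begin{proposition}\label{prop:round}
If the algorithm does not abort, it outputs a Latin transversal. Given (B1), (B2) and (\ref{eq:ycirc}), whp it does not abort.
\end{proposition}
\begin{proof}
The output has one cell in each line, and it lies in the support of $w$. We have seen that a held color cannot be repeated. A free color offers at most one cell per block, and none after it is used. This proves the first claim.

Put $\pi_{k,c}=0$ if $c$ selects no cell in block $k$. Step 4 decreases $f_c$ by $\pi_{k,c}f_c\le(1+\eta)\lambda_{k,c}$. Therefore, at all times,
$$
f_c\ge1-(1+\eta)(1-3\eta)\ge2\eta,\qquad\pi_{k,c}\le\beta/\eta\le1/2,\qquad\sum_k\pi_{k,c}\le1/\eta.
$$
Let $\chi_c=[\text{$c$ is unused}]/f_c\le1/(2\eta)$. Given everything before step 3, color $c$ is used in block $k$ with probability $\pi_{k,c}$. So $\chi_c$ is a martingale; we freeze it if the algorithm aborts.

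Fix a block $k^*$. For each free color $c$, let $Y_c$ be the restriction of $y^\circ$ to the light cells of color $c$ in that block. Then $\|Y_c\|\le\beta$. By (\ref{eq:cs2}), both $\sum_cY_cY_c^\top$ and $\sum_cY_c^\top Y_c$ have norm at most $2\beta$. Consider the martingale $Z=\sum_c(\chi_c-1)Y_c$. While an earlier block $k$ is processed, $Z$ changes by $\bE W-W$. Here the expectation is over step 3, and
$$
W=\sum_{c\text{ used in block }k}\frac{\chi_c}{1-\pi_{k,c}}\,Y_c,
$$
with $\chi_c$ taking its value before step 3. The coefficients are at most $1/\eta$, and by (B2) fewer than $L$ terms are nonzero. Hence $\|W\|\le L\beta/\eta$, and (\ref{eq:cs1}) gives
$$
\bE WW^\top\preceq L\eta^{-2}\sum_c\pi_{k,c}Y_cY_c^\top.
$$
Summed over $k$, the right side has norm at most $2L\beta/\eta^3$. The same holds for the transpose. By Lemma~\ref{lem:freedman}, whp $\|Z\|\lesssim\sqrt\gamma$ when we reach block $k^*$. Replacing each $Y_c$ by its sum over a given line, the same argument shows that the line sums of $Z$ are $\tO(\sqrt\gamma)$.

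Now consider step 1 for block $k^*$. The matrix $y'$ has conditional mean $y^\circ+Z$ on this block. Its light part is a sum of independent matrices $E_c$, one for each color. They satisfy $\|E_c\|\le\beta/\eta$ and
$$
\bE E_cE_c^\top\preceq\beta\eta^{-2}\diag(\text{row sums of }Y_c),
$$
and similarly for columns. Likewise, the sum of $E_c$ over a line has second moment at most $\beta\eta^{-2}$ times the sum of $Y_c$ over that line. By Lemma~\ref{lem:freedman} again, whp the norm and the line sums of $y'-y^\circ$ on this block are $\tO(\sqrt\gamma)$, and so at most $\zeta$ in absolute value.

By (\ref{eq:ycirc}) and Lemma~\ref{lem:cuts}(a), $y'$ then has line sums $1\pm4\zeta$ and is a $\kappa^3/6$-expander. Since $\eta\kappa^3/6\ge4\zeta$, Lemma~\ref{lem:balance} with $r^+=r^-=\eta y'$ shows that step 2 succeeds. A union bound over $k^*$ finishes the proof.
\end{proof}

\section{The main theorem and its applications}\label{sec:apps}
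\begin{proof}[Proof of Theorem~\ref{thm:main}]
One trial consists of finding the stars, running the resampling process, drawing the blocks, computing $y^\circ$ and rounding it. We abandon the trial if some $d_c$ exceeds $1-\eta$, or if a later stage fails. By Theorem~\ref{thm:frac} and Propositions~\ref{prop:blocks} and~\ref{prop:round}, whp the trial outputs a Latin transversal. In particular, one exists. We check the output and repeat if necessary.

It remains to bound the time for a trial. Each line has at most $1/\gamma$ stars, and we store only their colors and the numbers $z_s$. All data indexed by colors are kept in balanced search trees. Finding the stars takes $2n\zeta^{-8}$ reads. The process makes at most $T\Lambda=O(nL^6)$ picks. Computing $\hat w$ takes $O(nb)$ reads, and computing $y^\circ$ takes time $O(nb\zeta^{-2}\log n)$. Each block is then rounded in time polynomial in $b$. The matrices $y$, $y^*$ and $\hat y$ occur only in the analysis. Our estimates tolerate additive errors of $n^{-10}$ in the entries of $y^\circ$ and $y'$, so numbers of $L^{O(a)}$ bits suffice. The total time is $nL^{O(a)}=n(\epsilon^{-1}\log n)^{O(1)}$.
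\end{proof}

\subsection{Partial transversals and the threshold}
To \emph{pad} a matrix by $k$, we add $k$ rows and $k$ columns and give each new cell a color of its own. A Latin transversal of the padded matrix has at most $2k$ cells in the new lines. So it has at least $n-k$ cells in the original matrix.

\begin{corollary}\label{cor:partial}
Suppose that $n\ge n_0$, $\Delta\le n$ and $n^{-\delta}\le\epsilon\le1/2$. Then a partial Latin transversal with at least $n-\lceil2\epsilon n\rceil$ cells can be found in expected time $n(\epsilon^{-1}\log n)^{O(1)}$.
\end{corollary}
\begin{proof}
Pad by $k=\lceil2\epsilon n\rceil$; the new cells need not be stored. Since $n\le(1-\epsilon)(n+k)$, Theorem~\ref{thm:main} applies.
\end{proof}

\begin{corollary}\label{cor:threshold}
Let $\Delta^*(n)$ be the largest integer such that every $n\times n$ matrix with $\Delta\le\Delta^*(n)$ has a Latin transversal. For large $n$,
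$$
\lfloor n-n^{1-\delta}\rfloor\le\Delta^*(n)<n-\lfloor\sqrt n/3\rfloor.
$$
\end{corollary}
\begin{proof}
The lower bound is Theorem~\ref{thm:main}. For the upper bound, \cite{cchmp} constructs for each $m$ an $m\times m$ matrix with $\Delta=m$ in which every partial Latin transversal has at most $m-(\frac1{2\sqrt2}-o(1))\sqrt m$ cells. Take $k=\lfloor\sqrt n/3\rfloor$ and $m=n-k$, and pad this matrix by $k$. Since $1/3<1/(2\sqrt2)$, the result has no Latin transversal.
\end{proof}

It is natural to ask whether $\Delta^*(n)=n-\Theta(\sqrt n)$. By padding, this would imply the conjecture of \cite{cchmp} that a matrix with $n$ colors, each appearing $n$ times, has a partial Latin transversal of size $n-O(\sqrt n)$. We leave both questions open.

\subsection{Enumeration}
\begin{corollary}\label{cor:count}
Under the hypotheses of Theorem~\ref{thm:main}, $A$ has at least $n!\,(\epsilon^{-1}\log n)^{-O(n)}$ Latin transversals.
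\end{corollary}
\begin{proof}
A trial can output a given permutation only if all its cells lie in the blocks. This has probability $\prod_kb_k!/n!\le(b+1)^n/n!$. A trial succeeds with probability at least $1/2$, so there are at least $n!/(2(b+1)^n)$ Latin transversals.
\end{proof}

\end{document}
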